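\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\kw}[1]{\mathsf{#1}}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lc}{\operatorname{lc}}

\title{Deciding Equivalence of Probabilistic Loops\\ with Local Counters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The metalanguage for guarded iteration interprets loops as processes that
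produce finite or infinite traces. We ask when equality of such behaviours
can be decided for programs that toss coins and compute with unbounded
natural numbers. We prove that it is decidable for arbitrarily nested loops
with local counters, provided that each command accesses only the innermost
counter in scope. Underlying this is a theorem about automata: equivalence is
decidable for weighted pushdown automata whose reachable stack contents grow
polynomially. In particular, it is decidable for probabilistic, for
field-weighted and for unambiguous one-counter automata, with zero tests and
silent moves. To our knowledge these one-counter problems were open. The proof
bounds the length of a shortest counterexample. We show that, for every
weighted context-free grammar, a shortest word of non-zero weight contains no
high powers, and that counter automata satisfy polynomial identities which
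eliminate all long words without high powers.
\end{abstract}

\section{Introduction}\label{sec:intro}

A guarded loop performs an action before it starts its next round, so it has a
well-defined behaviour whether or not it terminates. Goncharov, Rauch and
Schr\"oder~\cite{GRS} turn this observation into a programming language, the
\emph{metalanguage for guarded iteration}, whose semantics is parametrized by a
monad of effects. For an instance with natural numbers and output, they prove
that the denotation of a program is exactly the trace that it produces.
Adequacy thus tells us what it means for two programs to be equal. It leaves
open how to find out whether they are.

The answer depends on the data and on the effects. For programs over finite
data with probabilistic choice, equality of trace distributions is decidable by
linear algebra~\cite{Schutzenberger}. For deterministic programs with one
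counter, or even a stack, it is decidable by the theorems of Valiant and
Paterson~\cite{VP} and of S\'enizergues~\cite{Senizergues}. With two freely
accessible counters it is undecidable~\cite{Minsky}. The combination of
probability with a single unbounded store has resisted these methods. For a
stack, it is interreducible with the long-standing problem of multiplicity
equivalence of context-free grammars~\cite{FJKW}. As far as we know, it has
remained open even for one counter.

\begin{figure}[t]
\[
\begin{array}{l@{\qquad}l}
\kw{loop}_e\,\bigl((\kw{inc};\kw{raise}_e)\oplus_{1/2}\kw{skip}\bigr);
   &\text{choose a number silently}\\
\kw{loop}_f\,\kw{dec}(\kw{skip},\ a.\kw{raise}_f)
   &\text{print that many letters}\\[2ex]
\kw{loop}_f\,(\kw{skip}\oplus_{1/2}a.\kw{raise}_f)
   &\text{toss a coin before each letter}
\end{array}
\]
\caption{Two programs that print $a^n$ with probability $2^{-n-1}$.}
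\label{fig:intro}
\end{figure}

Fig.~\ref{fig:intro} shows the source of the difficulty. The output does not
determine the value of the counter. After a given output, a program is in a
mixture of configurations, these mixtures span a space of infinite dimension,
and two equivalent programs may use their counters in unrelated ways.

We solve the problem for one counter, and more generally for any number of
counters that obey the block structure of the program. Trace equivalence of
such programs is decidable (Theorem~\ref{thm:programs}). We derive this from a
computable bound on the length of a shortest word that distinguishes two
weighted \emph{nested counter automata} (Theorem~\ref{thm:bound}). The bound
does not depend on the weights or on the field that they come from. It also
decides equivalence of unambiguous one-counter automata, and of weighted
pushdown automata with polynomially many stack contents of each height
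(Corollaries~\ref{cor:automata} and~\ref{cor:pushdown}). We do not settle the
case of an unrestricted stack.

The proof considers the lexicographically least word $w$ among the shortest
distinguishing words, and plays two facts against each other. First, $w$
contains no high power of a short word. This holds for all weighted
context-free grammars, and comes from linear algebra over a skew field.
Second, a long word without such powers is always a linear combination of
lexicographically smaller words, as far as counter automata of a given size can
tell. Away from zero, a counter automaton acts like a matrix over a commutative
ring, so it satisfies the polynomial identities of matrices. What remains of
such an identity factors through the configurations in which the innermost
counter is zero, and this removes one counter from the problem.

\paragraph{Related work}
Forejt, Jan\v car, Kiefer and Worrell~\cite{FJKW} decide language equivalence
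of probabilistic pushdown automata over a one-letter alphabet. Balaji,
Clemente, Nosan, Shirmohammadi and Worrell~\cite{BCNSW} give complexity bounds
for multiplicity equivalence on one-letter and on bounded languages. A
B\'ezout-type bound on orders of vanishing is central there, and we use one
too (Lemma~\ref{lem:bezout}). The closest result on counters is due to Mathew,
Penelle, Saivasan and Sreejith~\cite{MPSS}, who decide equivalence of weighted
one-counter automata in which the input determines the counter value.
Czerwi\'nski and Hofman~\cite{CH} decide equivalence of unambiguous vector
addition systems, which have no zero tests. On the negative side, Xiao and
Sun~\cite{XS} have recently shown that equivalence of deterministic recursion
schemes is undecidable at order four.

Several of our tools have a history in this area. Harju and
Karhum\"aki~\cite{HK} introduced skew fields of series over products of free
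groups to decide equivalence of multitape automata. Raz~\cite{Raz} applied
matrix identities to multiplicity equivalence of restricted grammars.
Shirshov's lemma~\cite{Shirshov} is the classical way to shorten words using a
polynomial identity. Splitting a run at its first and last visit to zero is
standard for random walks, and is used for probabilistic counter automata
in~\cite{EWY}. Our contributions are Propositions~\ref{prop:powers}
and~\ref{prop:identities} and their combination.

\paragraph{Plan of the paper}
Section~\ref{sec:programs} defines the programs and their equivalence.
Section~\ref{sec:automata} introduces nested counter automata, states the
length bound and derives it from the two propositions, which are proved in
Sections~\ref{sec:powers} and~\ref{sec:identities}. Section~\ref{sec:decide}
gives the decision procedures, and Section~\ref{sec:concl} concludes.

\section{Probabilistic Loops with Local Counters}\label{sec:programs}

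Throughout, $\Sigma$ is a finite, linearly ordered alphabet. Words of equal
length are compared lexicographically.

\paragraph{The instance of the metalanguage}
We use the metalanguage of~\cite{GRS} with its type $\N$ and its operations
$\mathit{zero}$, $\mathit{succ}$ and $\mathit{pred}$. The effects are
$\mathit{put}_a\colon 1\to 0[1]$ for $a\in\Sigma$ and
$\mathit{flip}_p\colon 1\to 0[1+1]$ for $p\in P=\Q\cap(0,1)$. The square
brackets say that both effects guard the computation that follows them. We
interpret the language in the monad
\[
  TX=\nu\gamma.\;X+\Sigma\times\gamma+P\times\gamma\times\gamma
\]
on sets. Its elements are finite or infinite trees built from outputs and coin
tosses, with leaves in $X$. This is one of the coalgebraic resumption monads
of~\cite{GRS}, so guarded loops have unique solutions in it.

\paragraph{Commands}
The programs we consider are most easily written in imperative notation:
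\begin{align*}
 c ::={}& \kw{skip}\mid c;c\mid a.c\mid c\oplus_p c\mid \kw{inc}\mid
          \kw{dec}(c,c)\mid\kw{local}\;c\\
        &\mid \kw{loop}_e\,c\mid\kw{try}\;c\;\kw{catch}_e\,c\mid\kw{raise}_e .
\end{align*}
The \emph{level} of a subcommand is one plus the number of enclosing
$\kw{local}$ blocks. Each level $i$ has a counter $n_i$, and $\kw{inc}$ and
$\kw{dec}$ act on the counter of their own level. The command
$\kw{dec}(c,c')$ runs $c$ if that counter is zero, and otherwise decrements it
and runs $c'$. Raising the exception of a loop starts its next round.
Fig.~\ref{fig:transl} defines each command of level $i$ as a computation that
returns the new value of $n_i$.

\begin{figure}[t]
\begin{align*}
\overline{\kw{skip}}&=\kw{ret}\;n_i
  \qquad\qquad \overline{\kw{inc}}=\kw{ret}\;\mathit{succ}\,n_i
  \qquad\qquad \overline{\kw{raise}_e}=\kw{raise}_e\,n_j\\
\overline{c;c'}&=\kw{do}\;n_i\gets\overline c;\ \overline{c'}
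  \qquad\qquad \overline{a.c}=\mathit{put}_a(\star)\mathbin{\&}\overline c\\
\overline{c\oplus_p c'}&=\kw{gcase}\;\mathit{flip}_p(\star)\;\kw{of}\;
   \kw{inl}\,x\mapsto\kw{init}\,x;\ \kw{inr}\,y\mapsto
   (\kw{case}\;y\;\kw{of}\;\kw{inl}\,\_\mapsto\overline c;\
    \kw{inr}\,\_\mapsto\overline{c'})\\
\overline{\kw{dec}(c,c')}&=\kw{do}\;z\gets\mathit{pred}(n_i);\
   \kw{case}\;z\;\kw{of}\;\kw{inl}\,\_\mapsto\overline c;\
   \kw{inr}\,n_i\mapsto\overline{c'}\\
\overline{\kw{local}\;c}&=\kw{do}\;n_{i+1}\gets\kw{ret}\;\mathit{zero};\
   \_\gets\overline c;\ \kw{ret}\;n_i\\
\overline{\kw{loop}_e\,c}&=\kw{handleit}\;e=n_i\;\kw{in}\;
   (\kw{do}\;n_i\gets\kw{ret}\;e;\ \overline c)\\
\overline{\kw{try}\;c\;\kw{catch}_e\,c'}&=\kw{handle}\;e\;\kw{in}\;\overline c\;
   \kw{with}\;(\kw{do}\;n_i\gets\kw{ret}\;e;\ \overline{c'})
\end{align*}
\caption{Commands of level $i$ in the metalanguage. Here $j$ is the level at
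which $e$ is bound, and bound variables are renamed apart as usual.}
\label{fig:transl}
\end{figure}

A \emph{counter program} is a command $c$ without free exceptions whose
translation is well typed. It is run with $n_1=0$, and the final value of $n_1$
is discarded. Typing requires each loop to be guarded by an output or a coin
toss. This excludes no behaviour, since a loop body $c$ can be replaced with
$c\oplus_{1/2}c$. In particular, a program may run forever without output.

\paragraph{Trace equivalence}
Follow the tree denoted by $c$ from its root, turning left with probability $p$
at each node $\mathit{flip}_p$. This yields a probability distribution on three
kinds of outcome: a finite trace followed by termination, a finite trace
followed by silent divergence, and an infinite trace. Two programs are
\emph{trace equivalent} if their distributions agree. For $w\in\Sigma^*$ put
\[
 \mathit{term}_c(w)=\Pr[c\text{ prints }w\text{ and terminates}],\qquad
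 \mathit{pre}_c(w)=\Pr[\text{the output of }c\text{ begins with }w].
\]
These events generate the $\sigma$-algebra of outcomes and, with the empty
event, are closed under intersection. Hence $\mathit{term}_c$ and
$\mathit{pre}_c$ determine the distribution.

\begin{theorem}[Decidability]\label{thm:programs}
Trace equivalence of counter programs is decidable.
\end{theorem}

\noindent The restriction to the innermost counter cannot be dropped. If
commands of level $2$ may also operate on $n_1$, then programs simulate
two-counter machines, and equivalence to the terminating program $\kw{skip}$ is
undecidable.

\section{Nested Counter Automata}\label{sec:automata}

The \emph{operations of depth $d$} are $\kw{nop}$ and $\kw{inc}_i$,
$\kw{dec}_i$, $\kw{zero}_i$ for $1\le i\le d$. They act on tuples
$(n_1,\dots,n_d)\in\N^d$. The operation $\kw{nop}$ is always enabled and
changes nothing. An operation with index $i$ is enabled only if
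$n_{i+1}=\dots=n_d=0$. Subject to this, $\kw{inc}_i$ increments $n_i$,
$\kw{dec}_i$ requires $n_i>0$ and decrements it, and $\kw{zero}_i$ requires
$n_i=0$ and changes nothing.

\begin{definition}[Nested counter automata]
An \emph{automaton of depth $d$} over a field $k$ has a finite set of states,
an initial state, a set of final states, and a set of transitions $(p,a,o,q)$.
Here $p,q$ are states, $a\in\Sigma\cup\{\varepsilon\}$, and $o$ is an operation
of depth $d$. Each transition has a non-zero weight in $k$. A run is
\emph{accepting} if it leads from the initial state to a final state, with all
counters zero at both ends. Its weight is the product of the weights of its
transitions. The automaton is \emph{admissible} if
\begin{itemize}
\item[(a)] every word has finitely many accepting runs, or
\item[(b)] $k=\R$, all weights are positive, and for every word the sum of the
  weights of its accepting runs is finite.
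\end{itemize}
The \emph{behaviour} $\sem{\cA}\colon\Sigma^*\to k$ of an admissible automaton
$\cA$ sends a word to the sum of the weights of its accepting runs.
\end{definition}

\noindent Depth $1$ gives the one-counter automata with zero tests. Automata
without $\varepsilon$-transitions satisfy~(a), and probabilistic automata
satisfy~(b). Acceptance with arbitrary counter values can be simulated by
\emph{clearing} the counters from the innermost outwards, each by a loop of
$\kw{dec}_i$ followed by $\kw{zero}_i$. Clearing is deterministic, so it
preserves weights and numbers of runs.

\begin{lemma}\label{lem:compile}
From a counter program $c$ one can construct two automata of kind~(b), with
rational weights, whose behaviours are $\mathit{term}_c$ and, on non-empty
words, $\mathit{pre}_c$.
\end{lemma}

\begin{proof}
Take the control-flow graph of $c$, whose states are the entry and exit points
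of subcommands, and let $d$ be the largest level. An output is a transition
reading its letter. A coin toss gives two $\varepsilon$-transitions of weights
$p$ and $1-p$, and all other weights are $1$. At level $i$, translate
$\kw{inc}$ by $\kw{inc}_i$, and the two branches of $\kw{dec}$ by $\kw{zero}_i$
and $\kw{dec}_i$. Leaving $\kw{local}$ blocks, normally or by an exception,
clears their counters. Thus $n_{i+1}=\dots=n_d=0$ holds whenever control is at
level $i$, and the required operations are enabled.

By induction on commands, unfolding this graph and retaining only outputs and
coin tosses gives the tree denoted by $c$. In the case of a loop, the unfolding
satisfies the fixpoint equation, whose solution is unique. For
$\mathit{term}_c$, clear the counters at the exit of $c$ and accept. For
$\mathit{pre}_c$, instead add to each output transition a copy that leads to a
state which clears the counters and accepts. In both cases the accepting runs
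on a word describe disjoint events whose union is the required event.
\end{proof}

\paragraph{Algebraic series}
We identify a function $f\colon\Sigma^*\to k$ with the series
$\sum_w f(w)\,w$ in non-commuting letters. A \emph{quadratic system} with $m$
unknowns has the form
\begin{equation}\label{eq:system}
  u_i=\sum_{a\in\Sigma}c_{ia}\,a+\sum_{j,l=1}^m c_{ijl}\,u_ju_l
  \qquad(1\le i\le m)
\end{equation}
with coefficients in $k$. By induction on the length of words, it has a unique
solution with $u_i(\varepsilon)=0$ for all $i$. We say that it \emph{defines}
$u_1$. Quadratic systems are weighted context-free grammars in Chomsky normal
form. The next lemma is standard (cf.~\cite{KS}); we include the argument
because silent moves are allowed.

\begin{lemma}\label{lem:algebraic}
If $\cA$ is admissible, has depth $d$ and has at most $s$ states, then the
restriction of $\sem\cA$ to non-empty words is defined by a quadratic system.
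Its number of unknowns is bounded by a computable function of $s$, $d$ and
$|\Sigma|$.
\end{lemma}

\begin{proof}
Represent the counters by the stack $X_0X_1^{n_1}\cdots X_d^{n_d}$, with its
top on the right. Whether an operation is enabled depends only on the top
symbol, so $\cA$ is a pushdown automaton. The triple construction gives a
weighted grammar whose derivation trees correspond bijectively to accepting
runs, preserving words and weights. With auxiliary nonterminals we may assume
that all productions have one of the forms $Y\to\varepsilon$, $Y\to a$,
$Y\to Z$, $Y\to ZZ'$. The number of nonterminals is computably bounded.

Delete the nonterminals that occur in no complete derivation. Every remaining
partial derivation extends to a complete one. So each nonterminal derives each
word in finitely many ways in case~(a), and with finite total weight in
case~(b). For the same reason, if $Y$ derives a non-empty word, then the total
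weight $c(X,Y)$ of the derivation contexts from $X$ to $Y$ with empty yield is
a finite sum in case~(a), and a convergent sum in case~(b).

A derivation of a non-empty word from $X$ consists, in a unique way, of such a
context followed by a production $Y\to a$, or by a production $Y\to ZZ'$ in
which both $Z$ and $Z'$ yield non-empty words. Summing over these choices gives
a system~\eqref{eq:system} with one unknown for each nonterminal.
\end{proof}

\noindent The main result of the paper is the following.

\begin{theorem}[Shortest counterexamples]\label{thm:bound}
From $s$, $d$ and $|\Sigma|$ one can compute a number $N$ with the following
property. Any two admissible automata of depth at most $d$, with at most $s$
states and over the same field, have the same behaviour if they agree on all
words of length less than $N$.
\end{theorem}

\noindent Given $F\colon\N\to\N$, call a word \emph{$F$-bounded} if it has no
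factor $x^{F(|x|)}$ with $x$ non-empty. A \emph{reduction} of a word $w$ is a
polynomial $\varphi=\sum_v\varphi_v\,v\in\Z\langle\Sigma\rangle$ that is the
sum of $w$ and an integer combination of smaller words of the same length. The
work lies in the next two propositions.

\begin{proposition}[No high powers]\label{prop:powers}
There is a function $F_m(\ell)$, computable in $m$ and $\ell$, such that the
following holds over every field. If $f\ne0$ is defined by a quadratic system
with $m$ unknowns, then every shortest word $w$ with $f(w)\ne0$ is
$F_m$-bounded.
\end{proposition}

\begin{proposition}[Identities]\label{prop:identities}
From $s$, $d$, $|\Sigma|$ and an algorithm for a function $F\colon\N\to\N$ one
can compute $N\ge1$ with the following property. Every $F$-bounded word of
length at least $N$ has a reduction $\varphi$ such that
$\sum_v\varphi_v\,\sem\cA(v)=0$ for all admissible automata $\cA$ of depth $d$
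with at most $s$ states.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Adding unused counters, we may assume that both automata have depth $d$. Let
$f$ be the difference of their behaviours, and suppose that $f(\varepsilon)=0$.
Take the two systems from Lemma~\ref{lem:algebraic}, and add an unknown whose
right-hand side is the difference of their first right-hand sides. This defines
$f$. After padding with zero unknowns, the number $m$ of unknowns is computable
from $s$, $d$ and $|\Sigma|$. Let $N$ be given by
Proposition~\ref{prop:identities} for $F=F_m$.

Suppose that $f\ne0$, and let $w$ be the least among the shortest words with
$f(w)\ne0$. By Proposition~\ref{prop:powers}, $w$ is $F_m$-bounded. If
$|w|\ge N$, then a single reduction $\varphi$ of $w$ serves for both automata,
so
\[
  f(w)=-\sum_{v<w}\varphi_v\,f(v)=0 .
\]
This is a contradiction. Hence $|w|<N$.
\end{proof}

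\section{Powers in Shortest Words}\label{sec:powers}

We prove Proposition~\ref{prop:powers}. Fix a system~\eqref{eq:system} defining
$f=u_1$, and a word $x=x_0\cdots x_{\ell-1}$ with $\ell\ge1$. For fixed words
$y,z$, the series $\sum_nf(yx^nz)\,t^{n\ell}$ is algebraic in $t$, but its
complexity grows with $|y|+|z|$. We show that its order of vanishing is
nevertheless bounded, independently of $y$ and $z$, for a suitable shortest
context $(y,z)$ in which it is non-zero. To this end we treat all contexts at
once, as coefficients in a skew field.

\paragraph{The periodic part}
For $a\in\Sigma$ let $X_a$ be the $\ell\times\ell$ matrix, indexed by
$\Z/\ell\Z$, that has entry $t$ at $(p,p+1)$ whenever $x_p=a$, and zeros
elsewhere. For a word $v$, let $X_v$ be the corresponding product. The $(0,0)$
entry of $X_v$ is $t^{|v|}$ if $v$ is a power of $x$, and is $0$ otherwise. The
matrices $Y_i=\sum_vu_i(v)X_v$ have entries in $t\,k[[t]]$ and satisfy
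\begin{equation}\label{eq:Y}
  Y_i=\sum_ac_{ia}X_a+\sum_{j,l}c_{ijl}\,Y_jY_l .
\end{equation}
Put $M=m\ell^2$ and $\beta=2^M$. Let $V_n\subseteq k[[t]]$ be the space of
values of polynomials of degree at most $n$ at $t$ and the $M$ entries of the
$Y_i$. We write $\ord$ for the order of vanishing in $t$.

\begin{lemma}\label{lem:bezout}
Every non-zero element of $V_n$ has order at most $\beta n$. Consequently
$\dim_kV_n\le\beta n+1$.
\end{lemma}

\begin{proof}
Read~\eqref{eq:Y} as $M$ equations of degree at most $2$ in affine space of
dimension $M+1$. Their Jacobian matrix with respect to the entries of the $Y_i$
is the identity at the origin. So the completed local ring of their zero scheme
at the origin is $k[[t]]$. Let $q$ be a polynomial of degree at most $n$ whose
value has finite order $e>0$. Then the origin is an isolated common zero of the
equations and $q$, of multiplicity $e$. By B\'ezout's inequality, the
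multiplicity of an isolated solution of $M+1$ equations in $M+1$ variables is
at most the product of their degrees~\cite[\S12.3]{Fulton}. Hence $e\le2^Mn$.
It follows that $V_n$ embeds into $k[[t]]/(t^{\beta n+1})$.
\end{proof}

\paragraph{The contexts}
Let $\Phi$ be the free group on $\Sigma$ and let
$G=\Phi\times\Phi^{\mathrm{op}}$. For words $y,z$ we write $y'=(y,1)$ and
$z''=(1,z)$. Thus $y'$ and $z''$ commute, and $(z_1z_2)''=z_2''z_1''$. The
group $G$ has a linear order that is invariant under multiplication on both
sides. Comparing total exponent sums first, we obtain such an order in which
$y'z''$ increases with $|y|+|z|$.

We use the Malcev--Neumann theorem~\cite{Neumann}: for any field $K$, the
series $\sum_{g\in G}c_g\,g$ with $c_g\in K$ and well-ordered support form a
skew field $K((G))$, in which $K$ is central. The \emph{leading coefficient}
$\lc(h)$ of a non-zero series $h$ is the coefficient of the least element of
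its support. It satisfies $\lc(hh')=\lc(h)\lc(h')$. Put
\[
  \mathbb S=k((G))\ \subseteq\ \mathbb K=k((t))((G)) .
\]
The elements $y'z''$ form a well-ordered set. So $\mathbb K$ contains the ring
$\mathbb A$ of all series $\sum_{y,z}c_{y,z}\,y'z''$ with $c_{y,z}\in k[[t]]$.

Let $W_n\subseteq\mathbb K$ be the left $\mathbb S$-span of $V_n$. Since $V_n$
is central, $W_nW_{n'}\subseteq W_{n+n'}$. Every coefficient of an element of
$W_n$ lies in $V_n$. Comparing coefficients also shows that a $k$-basis of
$V_n$ is independent over $\mathbb S$, so
$\dim_{\mathbb S}W_n=\dim_kV_n$.

The series of interest is
\[
  h=\sum_{y,z\in\Sigma^*}\Bigl(\sum_{n\ge0}f(yx^nz)\,t^{n\ell}\Bigr)\,y'z''
  \ \in\ \mathbb A .
\]

\begin{lemma}\label{lem:linear}
Let $r=M^2+3M$. Then $h$ is a component of the solution $\xi$ of a linear
system $Q\xi=\gamma$, where $Q$ is an $r\times r$ matrix that is invertible
over $\mathbb K$, and all entries of $Q$ and $\gamma$ lie in $W_1$.
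\end{lemma}

\begin{proof}
Define $L_i=\sum_yu_i(y)\,y'$ and $R_i=\sum_zu_i(z)\,z''$ in $\mathbb S$, and
define $\ell\times\ell$ matrices over $\mathbb A$ by
\[
 A_i=\sum_{y,v}u_i(yv)\,y'X_v,\qquad
 B_i=\sum_{v,z}u_i(vz)\,X_vz'',\qquad
 H_i=\sum_{y,v,z}u_i(yvz)\,y'X_vz'' .
\]
Then $h$ is the $(0,0)$ entry of $H_1$. In a product $u_ju_l$, the cut between
the two factors falls in $y$, in $v$ or in $z$. Summing over these cases, and
subtracting the boundary cuts that are counted twice, we obtain
from~\eqref{eq:system}
\begin{align*}
 A_i&=\sum_ac_{ia}(a'I+X_a)
      +\sum_{j,l}c_{ijl}\,(L_jA_l+A_jY_l-L_jY_l),\\
 B_i&=\sum_ac_{ia}(X_a+a''I)
      +\sum_{j,l}c_{ijl}\,(Y_jB_l+R_lB_j-R_lY_j),\\
 H_i&=\sum_ac_{ia}(a'I+X_a+a''I)
      +\sum_{j,l}c_{ijl}\,(L_jH_l+R_lH_j+A_jB_l-L_jB_l-R_lA_j).
\end{align*}
The entries of the $Y_i$ are central. So the first line is a linear system
$Q_A\xi_A=\gamma_A$ over $W_1$ for the column $\xi_A$ of the $M$ entries of the
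$A_i$. Likewise, the second line is a system $Q_B\xi_B=\gamma_B$. For each of
the $M$ entries $b$ of $\xi_B$, the column $\xi_Ab$ satisfies
$Q_A(\xi_Ab)-\gamma_Ab=0$. Regard the $M^2$ entries of these columns as further
unknowns. Then the third line is linear as well, and we write $Q_H$ for its
matrix of coefficients of the entries of the $H_i$.

Together these equations form a block triangular system of size $r$ over $W_1$,
whose diagonal blocks are $Q_A$, $Q_B$ and $Q_H$. Each of these blocks is the
identity minus a matrix over $\mathbb A$ whose entries have zero constant term
in $t$ and the letters. It is therefore inverted by a geometric series.
\end{proof}

\begin{lemma}\label{lem:ore}
Let $D_0\ge1$ be least such that $(1+1/r)^{D_0}>\beta D_0+1$. If $h\ne0$, then
$\ord\lc(h)\le\beta D_0$.
\end{lemma}

\begin{proof}
There is $D<D_0$ with $(r+1)\dim V_D>r\dim V_{D+1}$. Otherwise $\dim V_0=1$
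would give $\dim V_{D_0}\ge(1+1/r)^{D_0}$, contrary to
Lemma~\ref{lem:bezout}. Let $\lambda$ be the unit row vector with
$\lambda\xi=h$ in Lemma~\ref{lem:linear}. The map
\[
  W_D\times W_D^{\,r}\to W_{D+1}^{\,r},\qquad
  (\delta,\rho)\mapsto\delta\lambda-\rho Q
\]
is left $\mathbb S$-linear, and its domain has larger dimension than its
codomain. So $\delta\lambda=\rho Q$ for some $(\delta,\rho)\ne0$. Since $Q$ is
invertible, $\delta\ne0$. Now
\[
  \delta h=\rho Q\xi=\rho\gamma\in W_{D+1},
\]
so $\lc(\delta)\lc(h)$ is a non-zero element of $V_{D+1}$. As $\lc(\delta)$
lies in $V_D\subseteq k[[t]]$, Lemma~\ref{lem:bezout} gives
$\ord\lc(h)\le\beta(D+1)\le\beta D_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:powers}]
Put $F_m(\ell)=\beta D_0+1$, which depends only on $m$ and $\ell$. Let
$w=yx^nz$ be a shortest word with $f(w)\ne0$. Then $y'z''$ lies in the support
of $h$. Let $y_0'z_0''$ be the least element of this support, so that
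$|y_0|+|z_0|\le|y|+|z|$. By Lemma~\ref{lem:ore}, $f(y_0x^{n_0}z_0)\ne0$ for some
$n_0\le\beta D_0$. Since $w$ is shortest, $n\le n_0<F_m(\ell)$.
\end{proof}

\section{Identities of Counter Systems}\label{sec:identities}

We now prove Proposition~\ref{prop:identities}. We work with formal weights, so
that all sums over runs converge, and substitute the actual weights at the end.
Let $R$ be a commutative ring that is complete and separated with respect to an
ideal $\fn$.

\begin{definition}[Counter systems]
A \emph{system of depth $d$} over $R$ has a finite set of states, an initial
and a final weight in $R$ for each state, and a set of transitions $(p,o,q)$
with weights in $R$, where $o$ is an operation of depth $d$. We require every
cycle of transitions to contain a transition whose weight is in $\fn$. The
\emph{operator} of the system is the $\N^d\times\N^d$ matrix whose $(c,c')$
entry is the total weight of all runs from counter values $c$ to counter values
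$c'$, including initial and final weights. We write $\cO(d,s)$ for the set of
operators of systems with at most $s$ states.
\end{definition}

\noindent In a system with $s$ states, a run of length $n$ has weight in
$\fn^{\lfloor n/s\rfloor}$. So the entries of the operator are well defined,
and each row tends to $0$. Matrices whose rows tend to $0$ can be multiplied,
and multiplication is associative. Note that $\cO(0,s)\subseteq R$.

Operators are closed under scalar multiples, sums and products. For a sum, take
the disjoint union of two systems. For a product, also join each state $q$ of
the first system to each state $p$ of the second by a $\kw{nop}$ transition,
weighted by the final weight of $q$ times the initial weight of $p$. Keep only
the initial weights of the first system and the final weights of the second. In
both constructions the numbers of states add.

\paragraph{Symbols}
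Let $d\ge1$. We call $n_d$ the \emph{height}, and call a transition \emph{high}
if its operation is $\kw{nop}$, $\kw{inc}_d$ or $\kw{dec}_d$. At positive
height, exactly the high transitions are enabled. A \emph{free run} is a path
of high transitions along which the height ranges over $\Z$, with no condition
on its sign. The \emph{symbol} of a system is
\[
  \sigma=\sum_{n\in\Z}\sigma_nz^n,
\]
where $\sigma_n$ is the total weight of the free runs that change the height by
$n$, including initial and final weights. Symbols lie in the $\fn$-adic
completion of $R[z,z^{-1}]$, which is a commutative ring. The constructions
above turn scalar multiples, sums and products of systems into scalar
multiples, sums and products of their symbols.

\begin{lemma}[Removing a counter]\label{lem:factor}
Suppose that a system of depth $d\ge1$ with $s$ states has symbol $0$. Then its
operator $J$ satisfies
\[
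  J\bigl((c,n),(c',n')\bigr)=\sum_{p,q}u_p(n)\,M_{pq}(c,c')\,v_q(n')
  \qquad(c,c'\in\N^{d-1},\ n,n'\in\N),
\]
where $p,q$ range over the states, $u_p$ and $v_q$ are functions $\N\to R$ with
$v_q(n')\to0$ as $n'\to\infty$, and $M_{pq}\in\cO(d-1,s+1)$.
\end{lemma}

\begin{proof}
Define the following total weights.
\begin{itemize}
\item $H(n,n')$ counts the runs from height $n$ to height $n'$ that are never
  at height $0$, with initial and final weights.
\item $u_p(n)$ counts the runs from height $n$ that end at their first visit to
  height $0$, in state $p$, with initial weights.
\item $v_q(n')$ counts the runs that start in state $q$ at height $0$, never
  return to height $0$, and end at height $n'$, with final weights.
\end{itemize}
For $n=0$ and $n'=0$, the last two items count just the empty run. All these
runs use only high transitions, so they neither depend on nor change the other
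counters. A run counted by $v_q(n')$ has length at least $n'$, so
$v_q(n')\to0$.

Let $E_{pq}(c,c')$ be the total weight of the runs from $(p,c,0)$ to
$(q,c',0)$, without initial or final weights. Splitting a run at its first and
last visit to height $0$ gives
\begin{equation}\label{eq:real}
 J\bigl((c,n),(c',n')\bigr)=[c=c']\,H(n,n')
   +\sum_{p,q}u_p(n)\,E_{pq}(c,c')\,v_q(n').
\end{equation}
The height changes by at most one in each step. So a free run between
non-negative heights either stays positive or visits $0$, and it splits in the
same way. If $\mu_{pq}\in R$ is the total weight of the free runs from $p$ to
$q$ that do not change the height, then
\begin{equation}\label{eq:free}
 0=\sigma_{n'-n}=H(n,n')+\sum_{p,q}u_p(n)\,\mu_{pq}\,v_q(n').
\end{equation}
By~\eqref{eq:real} and~\eqref{eq:free}, the claimed formula holds with
$M_{pq}=E_{pq}-\mu_{pq}I$.

It remains to see that $E_{pq}\in\cO(d-1,s)$. Keep the states and the
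transitions whose operations have index less than $d$. Between any two states
put one $\kw{nop}$ transition. Its weight is the total weight of the original
$\kw{nop}$ and $\kw{zero}_d$ transitions between these states and of the
excursions between them, that is, the runs that leave height $0$ and end at
their first return. With initial state $p$ and final state $q$, this system has
operator $E_{pq}$. If the weight of a new transition is not in $\fn$, then the
original system has a path between its endpoints with no weight in $\fn$. So
the condition on cycles is inherited.
\end{proof}

\paragraph{Polynomial identities}
We use two classical theorems. The Amitsur--Levitzki theorem~\cite{AL} states
that the polynomial
\[
  S_{2m}(y_1,\dots,y_{2m})=\sum_{\pi}\operatorname{sgn}(\pi)\,
  y_{\pi(1)}\cdots y_{\pi(2m)},
\]
where $\pi$ ranges over all permutations, vanishes on $m\times m$ matrices over
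any commutative ring. Shirshov's lemma~\cite{Shirshov} (see
also~\cite[Ch.~7]{Lothaire}) states that for all $g,n,e$ there is $L$ such that
every word of length at least $L$ over an ordered alphabet of $g$ letters has
one of the following as a factor:
\begin{itemize}
\item a power $x^e$ with $1\le|x|\le n$;
\item a product $v_1\cdots v_n$ of non-empty words such that
  $v_{\pi(1)}\cdots v_{\pi(n)}<v_1\cdots v_n$ for all $\pi\ne\mathrm{id}$.
\end{itemize}
Such an $L$ can be computed by testing successive lengths.

\begin{lemma}\label{lem:shirshov}
From $m$, $|\Sigma|$ and an algorithm for $F$ one can compute $L\ge1$ such that
every $F$-bounded word of length at least $L$ has a reduction that vanishes on
$m\times m$ matrices over every commutative ring.
\end{lemma}

\begin{proof}
Apply Shirshov's lemma with $n=2m$ and $e=\max\{F(1),\dots,F(2m)\}$. An
$F$-bounded word has no factor of the first kind. So it can be written as
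$y\,v_1\cdots v_{2m}\,z$ with a factor of the second kind, and
$y\,S_{2m}(v_1,\dots,v_{2m})\,z$ is the required reduction.
\end{proof}

\noindent The following extension of Lemma~\ref{lem:shirshov} is the invariant
of our induction on the depth.

\begin{lemma}\label{lem:induction}
From $d$, $s$, $m$, $|\Sigma|$ and an algorithm for $F$ one can compute $N\ge1$
such that every $F$-bounded word $w$ of length at least $N$ has a reduction
$\varphi$ with the following property. For every $R$ and every family
$T=(T_a)_{a\in\Sigma}$ of $m\times m$ matrices over $\cO(d,s)$, we have
$\varphi(T)=0$.
\end{lemma}

\begin{proof}
We use induction on $d$, for all values of the other parameters at once. The
case $d=0$ is Lemma~\ref{lem:shirshov}. Let $d\ge1$, and take $L$ from
Lemma~\ref{lem:shirshov}. Let $\mathcal B$ be the set of $F$-bounded words of
length $L$, ordered lexicographically. We call its elements \emph{blocks}. If
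there are none, then $N=L$ will do. Otherwise choose a reduction $\varphi_B$ of
each block $B$ as in Lemma~\ref{lem:shirshov}, and put
\[
  s_1=|\Sigma|^Lm^LLs,\qquad r=|\mathcal B|\,m^2s_1,\qquad s_2=r(s_1+1).
\]

\emph{Step 1: blocks act through one counter fewer.} Let $T$ be as in the
statement, and put $J_B=\varphi_B(T)$. Choose systems for the entries of the
$T_a$. The constructions for sums and products give systems for the entries of
$J_B$, which we pad to exactly $s_1$ states. Their symbols are the entries of
$\varphi_B$ evaluated at $m\times m$ matrices of symbols. Since symbols
commute, these entries are $0$. So Lemma~\ref{lem:factor} applies to the
$(i,j)$ entry of each $J_B$. Write $u^{Bij}_p$, $M^{Bij}_{pq}$ and $v^{Bij}_q$
for the resulting data.

We collect them into matrices, using the $r$ tuples $(B,i,j,p)$ as indices. Let
$U$ have rows indexed by $\{1,\dots,m\}\times\N$. Its column $(B,i,j,p)$ is
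$u^{Bij}_p$ on $\{i\}\times\N$ and is zero elsewhere. Let $V$ have columns
indexed by $\{1,\dots,m\}\times\N$. Its row $(B,i,j,q)$ is $v^{Bij}_q$ on
$\{j\}\times\N$ and is zero elsewhere. Let $M_B$ be the $r\times r$ matrix with
entry $M^{Bij}_{pq}$ at $((B,i,j,p),(B,i,j,q))$, for all $i,j,p,q$, and with
zeros elsewhere. If $U$ and $V$ act as the identity on the first $d-1$
counters, then
\[
  J_B=U\,M_B\,V\qquad\text{for all }B\in\mathcal B .
\]
The rows of $V$ tend to $0$, so $VU$ is a well-defined $r\times r$ matrix over
$R$. Hence $Z_B=M_B\,VU$ is an $r\times r$ matrix over $\cO(d-1,s_2)$. For any
blocks $B_1,\dots,B_n,C$ we have
\begin{equation}\label{eq:sandwich}
  J_{B_1}\cdots J_{B_n}\,J_C=U\,Z_{B_1}\cdots Z_{B_n}\,M_C\,V .
\end{equation}

\emph{Step 2: reducing words of blocks.} Apply the induction hypothesis to
depth $d-1$, state bound $s_2$, matrix size $r$, alphabet $\mathcal B$ and the
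function $F'(\ell)=F(L\ell)$. None of these depends on $T$ or $R$. Let $n$ be
the resulting bound, and put $N=L(n+1)$.

Write an $F$-bounded word $w$ of length at least $N$ as
$w=B_1\cdots B_n\,C\,z$, with blocks $B_1,\dots,B_n,C$ and a remainder
$z\in\Sigma^*$. The word $B_1\cdots B_n$ over $\mathcal B$ is $F'$-bounded,
because a word of $\ell$ blocks has $L\ell$ letters. So it has a reduction
$\psi\in\Z\langle\mathcal B\rangle$ as in the induction hypothesis. Substitute
$\varphi_B$ for each $B$ in $\psi$, and put
\[
  \varphi=\psi\bigl((\varphi_B)_{B\in\mathcal B}\bigr)\,\varphi_C\;z
  \ \in\ \Z\langle\Sigma\rangle .
\]
Any product $\varphi_{B_1'}\cdots\varphi_{B_n'}$ is a reduction of
$B_1'\cdots B_n'$. All blocks have the same length, so the order on words of
$n$ blocks agrees with the order on the corresponding words over $\Sigma$.
Hence $\varphi$ is a reduction of $w$. Finally, \eqref{eq:sandwich} gives
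\[
  \varphi(T)=\psi(J)\,J_C\,z(T)=U\,\psi(Z)\,M_C\,V\,z(T)=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:identities}]
Take $N$ and $\varphi$ from Lemma~\ref{lem:induction}, with state bound $2s$
and matrix size $s$. Let $\cA$ be an admissible automaton, padded to exactly
$s$ states. Replace the weight of each transition by its own indeterminate. Let
$R$ be the ring of formal power series over $\Z$ in these indeterminates, and
let $\fn$ be the ideal that they generate.

For $a\in\Sigma$, let the $(p,q)$ entry of $T_a$ be the operator that counts
the runs from $p$ to $q$ consisting of $\varepsilon$-transitions followed by
one $a$-transition. It lies in $\cO(d,2s)$: take one copy of the states
carrying the $\varepsilon$-transitions, and let the $a$-transitions lead into a
second copy. Let $\alpha$ be the unit row vector of the initial configuration.
Let $\omega$ be the column vector giving, for each configuration, the total
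weight of the $\varepsilon$-runs to a final state with all counters zero. Then
\[
  \Theta(v)=\alpha\,T_{v_1}\cdots T_{v_{|v|}}\,\omega\ \in\ R
\]
is the sum of the formal weights of the accepting runs on $v$. From
$\varphi(T)=0$ we get $\sum_v\varphi_v\Theta(v)=0$ in $R$. In case~(a) each
$\Theta(v)$ is a polynomial. In case~(b) it converges absolutely at the weights
of $\cA$. In either case we may substitute these weights, which gives
$\sum_v\varphi_v\sem\cA(v)=0$.
\end{proof}

\noindent This completes the proof of Theorem~\ref{thm:bound}.

\section{Deciding Equivalence}\label{sec:decide}

By Theorem~\ref{thm:bound}, it suffices to compare finitely many weights.

\begin{corollary}\label{cor:automata}
The following problems are decidable for nested counter automata, and in
particular for one-counter automata with zero tests.
\begin{enumerate}
\item Equality of behaviours, for automata over a computable field in which
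  every word has finitely many accepting runs.
\item Equality of behaviours, for automata of kind~(b) with rational weights.
  This includes probabilistic automata with arbitrary
  $\varepsilon$-transitions.
\item Equality of languages, for unambiguous automata, that is, automata with
  at most one accepting run on each word.
\end{enumerate}
\end{corollary}

\begin{proof}
Construct the grammar from the proof of Lemma~\ref{lem:algebraic}, and delete
the nonterminals that occur in no complete derivation.

In~(1), no nonterminal derives itself in a positive number of steps with empty
context. So the finitely many derivations of a given word can be listed, and
its weight can be computed.

In~(2), fix a word $w$. The weights with which the nonterminals derive the
factors of $w$, including the empty one, are all finite. They form the least
non-negative solution of a finite system of polynomial equations with rational
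coefficients. So the weight of $w$ is first-order definable in the ordered
field of real numbers, effectively, and equality of two such weights is
decidable~\cite{Tarski}.

For~(3), give every transition the weight $1\in\Q$. The behaviour is then the
characteristic function of the language, and~(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:programs}]
By Lemma~\ref{lem:compile} and Corollary~\ref{cor:automata}(2), we can decide
whether $\mathit{term}_c=\mathit{term}_{c'}$ and whether
$\mathit{pre}_c=\mathit{pre}_{c'}$. Here we use that
$\mathit{pre}_c(\varepsilon)=1$ for every program $c$.
\end{proof}

\noindent The result can also be stated without mentioning counters. A pushdown
automaton has \emph{polynomial stack growth} if the number of its reachable
stack contents of height $n$ is bounded by a polynomial in $n$.

\begin{corollary}\label{cor:pushdown}
All three parts of Corollary~\ref{cor:automata} hold for pushdown automata of
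polynomial stack growth.
\end{corollary}

\begin{proof}
The reachable stack contents, read from the bottom up, form an effectively
regular language~\cite{Buchi}. Its prefix closure also has polynomial growth.
Hence, in a trimmed deterministic finite automaton for that closure, distinct
simple cycles are disjoint~\cite{SYZS}.

A path of this finite automaton therefore meets a bounded number of cycles, one
after another. Store in $n_i$ the number of completed turns around the $i$-th
cycle met. The rest of the path is one of finitely many possibilities, and we
keep it in the control state. Pushing or popping a symbol then changes at most
the counter of the last cycle met, and changes it by one. A pop at the point
where that cycle was entered uses a zero test to find out whether a turn has
been completed.

Split each move of the pushdown automaton into pops followed by pushes, so that
all intermediate stacks lie in the prefix closure. Each move is then simulated
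by a deterministic sequence of counter operations. After clearing the counters
on acceptance, we have a nested counter automaton whose accepting runs
correspond bijectively to the original ones, with the same words and weights.
\end{proof}

\section{Conclusions and Further Work}\label{sec:concl}

We have shown that equality of trace distributions is decidable for a fragment
of the metalanguage for guarded iteration that combines probabilistic choice,
exceptions, infinite behaviour and unbounded data. The fragment is delimited by
a scoping rule for counters, and dropping that rule makes the problem
undecidable. The argument applies to arbitrary field weights, and covers
weighted, probabilistic and unambiguous one-counter automata. We have not tried
to optimize the length bound, and the complexity of the problem is open already
at depth one.

The main remaining question concerns recursion in place of iteration, that is,
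an unrestricted stack. Proposition~\ref{prop:powers} already holds in that
generality. So a shortest counterexample to multiplicity equivalence of any two
context-free grammars is $F$-bounded, for a function $F$ computable from their
size. What does not carry over is Proposition~\ref{prop:identities}. With two
freely combinable stack symbols, the push operations generate a free algebra,
which satisfies no polynomial identity. Deciding the general problem by this
route would need a different way to eliminate long words without high powers.

\end{document}
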